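\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{convent}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Area}{\operatorname{Area}}

\title{The trace conjecture for exact groups\\ of cohomological dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an exact group of rational cohomological dimension at most two. We show that the action of its $\gamma$-element on $K_0(A\rtimes_r\Gamma)$ preserves the trace, for every unital coefficient algebra $A$ with an invariant tracial state. In particular $\Gamma$ satisfies the Kadison--Kaplansky conjecture if it is torsion-free. No curvature, rapid decay or finiteness assumption is needed.
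\end{abstract}

\section{Introduction}

Let $\tau$ be the canonical trace on the reduced $C^*$-algebra of a countable group $\Gamma$. For torsion-free $\Gamma$ the trace conjecture asserts that
\begin{equation}\label{integral}
\tau_*\big(K_0(C^*_r(\Gamma))\big)=\Z .
\end{equation}
It implies the Kadison--Kaplansky conjecture, that $0$ and $1$ are the only idempotents of $C^*_r(\Gamma)$, and it follows from surjectivity of the Baum--Connes assembly map $\mu$ \cite{Va}. It is known for groups with the Haagerup property \cite{HK}, for hyperbolic groups \cite{MY}, \cite{Pu1}, and for the groups with rapid decay treated by Lafforgue \cite{La1}. A counterexample to both conjectures has recently been announced \cite{OA}; see also \cite{Yu}. One would therefore like to know which general hypotheses on $\Gamma$ force \eqref{integral}.

An exact group has a $\gamma$-element, which acts on $K_0(A\rtimes_r\Gamma)$ as a projection onto the image of $\mu$. For such a group the problem is to prove that
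\begin{equation}\label{main}
\tau_*(\gamma\cdot x)=\tau_*(x).
\end{equation}
If $\Gamma$ is torsion-free and $A=\C$, the left hand side is the index pairing of $x$ with the reduced $\gamma$-element $\gamma_r\in KK(C^*_r(\Gamma),\C)$.

There are two established approaches to \eqref{main}. The first goes back to Connes' proof for free groups \cite{Co}: one represents $\gamma_r$ by a summable Fredholm module and compares its Chern character with $\tau$. Cabrera and Puschnigg \cite{CP} construct finitely summable representatives for all hyperbolic groups. As they point out, such modules are rare, and higher rank lattices have no nontrivial ones \cite{Pu2}. The second approach deforms $\gamma$ to $1$ through representations of slow growth \cite{La1}, \cite{La2}. With coefficients it is obstructed by strong property (T) \cite{La3}. For a non-uniform lattice in $Sp_4$ over a local field of positive characteristic it is obstructed even without coefficients \cite{Li}.

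In this paper we prove \eqref{main} without choosing a cycle for $\gamma$. Our result is the following (Theorem \ref{thm:gamma} and Corollary \ref{cor:KK}).

\medskip
\noindent{\it Let $\Gamma$ be a countable exact group of cohomological dimension at most two over $\Q$. Then \eqref{main} holds for every separable unital $\Gamma$-$C^*$-algebra $A$ with an invariant tracial state. If $\Gamma$ is torsion-free, it satisfies the trace conjecture and the Kadison--Kaplansky conjecture.}
\medskip

The hypothesis on the dimension holds whenever $\Gamma$ acts properly on a contractible two-dimensional complex. Exactness holds for linear groups \cite{GHW}, for subgroups of $Out(F_n)$ \cite{BGH}, and for groups of finite asymptotic dimension \cite{HR}. So the theorem applies to every two-dimensional subgroup of $SL_n(\Z)$ or of $Out(F_n)$. It also applies, with arbitrary tracial coefficients, to all discrete subgroups of simple algebraic groups of rank two over non-archimedean local fields. These include the lattices for which the obstructions just mentioned were found. Corollary \ref{cor:products} gives further examples of arbitrarily large dimension.

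The closest earlier results in dimension two seem to be the following. Eckmann \cite{Ec} treated idempotents of the group ring of a group of rational cohomological dimension two by means of cyclic homology. For the $C^*$-algebra, the conjecture was known for special families, such as one-relator groups \cite{BBV} and cocompact lattices in $p$-adic $SL_3$ \cite{La1}, for which one proves the Baum--Connes conjecture itself.

Let us describe the proof. By a construction of Higson \cite{Hi}, it suffices to show that two projections $p_0,p_1$ have the same trace if they become equivalent over a compact convex $\Gamma$-space $Z$. For each $\zeta\in Z$ the equivalence $v(\zeta)$ defines a flow on the Cayley graph whose divergence at every vertex is $\tau(p_0)-\tau(p_1)$. If this flow did not depend on $\zeta$ it would be invariant, and its divergence would vanish. Its variation is given by the closed paths which occur in the determinant form $v^{-1}dv$. To apply Stokes' theorem one needs, for each two-cell $\sigma$, a trace which weights a closed path by the multiplicity of $\sigma$ in its filling. This trace is not continuous in any evident sense, because exponentially many long paths surround $\sigma$.

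We remove the difficulty by sending a small, independent, random magnetic flux through every two-cell. This is possible because the dimension is two, and the projections survive it because the group is exact. Averaging over the flux damps a closed path exponentially in its {\it area}. This disposes of the paths which surround $\sigma$ from far away. The remaining paths pass near $\sigma$ and contribute an operator of small rank.

Several ingredients are borrowed. Factoring the trace through a boundary crossed product was proposed, for group rings, by Fuchs \cite{Fu}. The determinant form is that of de la Harpe and Skandalis \cite{dHS}. Small scalar twists were used by Gromov \cite{Gr} and by Hanke and Schick \cite{HS}. Differentiation with respect to a flux is familiar from the quantum Hall effect \cite{BES}, and the damping is the area law of lattice gauge theory \cite{Wi}. The new point is that the area law, combined with exactness, produces continuous traces attached to the two-cells.

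We do not prove the Baum--Connes conjecture for these groups: we only show that the classes it excludes have trace zero. Nor does the argument extend to general exact groups of higher dimension, where the fluxes through different cells cannot be chosen independently.

\tableofcontents

\section{Cayley graphs of two-dimensional groups}

\begin{convent}
In Sections 2--4 the group $\Gamma$ is generated by a finite set $S$ with $1\notin S$, and has cohomological dimension at most two over $\Q$. The letter $C$ denotes constants which may depend on $\Gamma$ and on the parameters $R,r$ introduced below. Further dependence is indicated by a subscript.
\end{convent}

\subsection{Linear fillings}

The Cayley graph has vertex set $\Gamma$, word metric $d$, and edge set $E=\Gamma\times S$. The edge $e=(x,s)$ runs from $e^-=x$ to $e^+=xs$. A {\bf path} may traverse edges in either direction, and we allow paths of length zero. A path $\pi$ defines a chain $[\pi]\in\Z[E]$. Put $\beta=2|S|+1$. At most $\beta^r$ paths of length $\le r$ start at a given vertex. A chain {\bf avoids} a set of vertices if no edge of its support has an endpoint in that set.

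Let $\cZ_\Q\subset\Q[E]$ be the space of cycles. The sequence
\[
0\to\cZ_\Q\to\Q[E]\to\Q[\Gamma]\to\Q\to0
\]
is exact, so $\cZ_\Q$ is a projective $\Q\Gamma$-module. Write it as a direct summand of a free module with $\Q$-basis $\cF=\Gamma\times I$. We call the elements of $\cF$ {\bf cells}. We obtain cycles $\partial\sigma\in\cZ_\Q$ and linear forms $m_\sigma:\cZ_\Q\to\Q$, both depending equivariantly on $\sigma\in\cF$, such that
\begin{equation}\label{fill}
c=\sum_{\sigma\in\cF}m_\sigma(c)\,\partial\sigma\qquad(c\in\cZ_\Q),
\end{equation}
with only finitely many nonzero coefficients. In measuring distances we identify the cell $(x,i)$ with the vertex $x$. Put
\[
\Area(c)=\#\{\sigma\in\cF:\ m_\sigma(c)\neq0\}.
\]

For an integer $R\ge1$ let $\cZ_R\subset\Z[E]$ be the subgroup generated by the closed paths of length $\le R$. It is a finitely generated $\Z\Gamma$-module. Hence the set
\[
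\cF_R=\{\sigma\in\cF:\ m_\sigma(\cZ_R)\ne0\}
\]
consists of finitely many orbits, and the numbers $m_\sigma(c)$, $c\in\cZ_R$, have a common denominator.

\subsection{Cycles which surround a cell from far away}

\begin{lemma}\label{short}
There is a nondecreasing function $D$ such that $m_\sigma(c)=0$ whenever $c\in\cZ_\Q$ has at most $k$ edges in its support and avoids the ball $B(\sigma,D(k))$.
\end{lemma}

\begin{proof}
The cycle $c$ is a rational combination of circuits contained in its support. Up to translation there are finitely many circuits with at most $k$ edges, and only finitely many of the forms $m_\sigma$ are nonzero on each of them.
\end{proof}

\begin{prop}\label{area}
For every $K>0$ there is a constant $C_K$ with the following property. If $c\in\cZ_R$ avoids $B(\sigma,\rho)$ and $m_\sigma(c)\neq0$, then
\begin{equation}
\Area(c)\ge K\rho-C_K .
\end{equation}
\end{prop}

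\begin{proof}
Choose an integer $L\ge1$ such that, for every $\sigma'\in\cF_R$, the cycle $\partial\sigma'$ has at most $L$ edges, all contained in $B(\sigma',L)$. Fix $k\ge1$ and let $D(kL)+L\le j\le\rho-L$. Consider the cycle
\[
c_j=\sum_{d(\sigma,\sigma')\le j}m_{\sigma'}(c)\,\partial\sigma' .
\]
If $\sigma'\in\cF_R$ and $d(\sigma,\sigma')>j$, then $\partial\sigma'$ avoids $B(\sigma,D(kL))$, so $m_\sigma(\partial\sigma')=0$ by Lemma \ref{short}. Hence $m_\sigma(c_j)=m_\sigma(c)\ne0$.

The edges of $c_j$ lie in $B(\sigma,j+L)$, where $c$ vanishes. By \eqref{fill}, each of them must therefore occur in some $\partial\sigma'$ with
\begin{equation}\label{annulus}
m_{\sigma'}(c)\ne0,\qquad j<d(\sigma,\sigma')\le j+2L .
\end{equation}
In particular $c_j$ avoids $B(\sigma,D(kL))$. By Lemma \ref{short} it has more than $kL$ edges, so more than $k$ cells satisfy \eqref{annulus}. Letting $j$ run through an arithmetic progression of difference $2L$ gives
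\[
\Area(c)\ge \frac{k}{2L}\,\big(\rho-D(kL)-2L\big).
\]
Since $k$ is arbitrary, this proves the claim.
\end{proof}

\subsection{Random connections}

A {\bf connection} is a function $u$ from $E$ to the unit circle, or equivalently a character of $\Z[E]$. We write $u(\pi)=u([\pi])$. The connections form a compact group $\cU$ on which $\Gamma$ acts. The Fourier coefficients of a measure $\nu$ on $\cU$ are $\widehat\nu(c)=\int u(c)\,d\nu(u)$, $c\in\Z[E]$. Put
\begin{equation}
\cU_R=\{u\in\cU:\ |u(\pi)-1|<1/R\ \text{ for all closed paths $\pi$ of length}\le R\}.
\end{equation}

\begin{prop}\label{random}
For every $R$ there are an invariant probability measure $\PP$ and finite complex measures $\PP_\sigma$, $\sigma\in\cF_R$, all carried by $\cU_R$ and with $g\PP_\sigma=\PP_{g\sigma}$, which have the following properties.
\begin{itemize}
\item[a)] For all $c\in\Z[E]$,
\begin{equation}\label{stokes}
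\widehat\PP(c)\cdot c=\sum_{\sigma\in\cF_R}\widehat\PP_\sigma(c)\,\partial\sigma .
\end{equation}
\item[b)] For every $K>0$ there is $C_K$ such that
\begin{equation}\label{damping}
|\widehat\PP_\sigma(c)|\le C_Ke^{-K\rho}\quad\text{whenever $c$ avoids }B(\sigma,\rho).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
Choose $\delta>0$ so small that $\delta\sum_\sigma|m_\sigma([\pi])|<1/R$ for all closed paths $\pi$ of length $\le R$. Every $t\in[-1,1]^{\cF_R}$ defines a character
\[
\theta_t(c)=\exp\Big(i\delta\sum_\sigma t_\sigma m_\sigma(c)\Big)
\]
of $\cZ_R$, and every connection which extends $\theta_t$ belongs to $\cU_R$. These extensions form a coset of the annihilator of $\cZ_R$. Let $\nu_t$ be the normalized Haar measure of this coset.

Let $f(y)=\max(0,1-|y|)$. Define $\PP$ by integrating $\nu_t$ against $\prod_{\sigma'}f(t_{\sigma'})dt_{\sigma'}$. Define $\PP_\sigma$ in the same way, with the factor $f(t_\sigma)$ replaced by $(i/\delta)f'(t_\sigma)$. These measures are equivariant, and $\PP_\sigma$ has total variation at most $2/\delta$. Their Fourier coefficients vanish outside $\cZ_R$. For $c\in\cZ_R$ they are
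\[
\widehat\PP(c)=\prod_{\sigma'}\psi\big(\delta m_{\sigma'}(c)\big),\qquad
\widehat\PP_\sigma(c)=m_\sigma(c)\,\widehat\PP(c),\qquad
\psi(y)=\Big(\frac{\sin(y/2)}{y/2}\Big)^2 .
\]
So a) follows from \eqref{fill}.

The nonzero numbers $m_{\sigma'}(c)$, $c\in\cZ_R$, are bounded away from zero. Hence there is $\kappa<1$ such that $\psi(\delta m_{\sigma'}(c))\le\kappa$ for all of them. Moreover $|y\,\psi(\delta y)|\le2/\delta$ for all $y$. Thus
\[
|\widehat\PP_\sigma(c)|\le(2/\delta)\,\kappa^{\Area(c)-1},
\]
and $\widehat\PP_\sigma(c)=0$ if $m_\sigma(c)=0$. Now b) follows from Proposition \ref{area}.
\end{proof}

\section{The path algebra}

Let $M$ be a von Neumann algebra with an action of $\Gamma$ and an invariant faithful normal tracial state $\tau$. We write the elements of $\cN=\mathcal L(\ell^2\Gamma)\,\overline\otimes\,M$ as matrices $(T(x,y))$ with entries in $M$. The group acts by $(gT)(gx,gy)=g(T(x,y))$ and preserves the semifinite trace $\Tr(T)=\sum_x\tau(T(x,x))$. The trace norm is denoted by $\|\cdot\|_1$, and the projection onto the vertex $x$ by $1_x$.

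\subsection{Path kernels}

\begin{definition}
A {\bf path kernel of range $\le r$} is a bounded function $a$ from the set of paths to $M$ which vanishes on paths of length $>r$. Its supremum norm is denoted by $|a|_\infty$. For a connection $u$ we define $a^u\in\cN$ by
\begin{equation}
a^u(x,y)=\sum_{\pi:\,x\to y}a(\pi)\,u(\pi),
\end{equation}
and we put $\|a\|_R=\sup_{u\in\cU_R}\|a^u\|$.
\end{definition}

Path kernels form an algebra under concatenation, and $a\mapsto a^u$ is a homomorphism. If $a$ has range $\le r$, then $\|a^u\|\le\beta^r|a|_\infty$. We write $a^1$ for the operator attached to the trivial connection. The next lemma is the only place in Sections 2--4 where exactness is used.

\begin{lemma}\label{exact}
Suppose that $\Gamma$ is exact, and let $r\ge1$ and $\varepsilon>0$. If $R$ is large enough, every path kernel of range $\le r$ satisfies
\begin{equation}
\|a\|_R\le\|a^1\|+\varepsilon\,|a|_\infty .
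\end{equation}
\end{lemma}

\begin{proof}
Exact groups have property A \cite{HR}, \cite{Oz}. So for every $\varepsilon'>0$ there are $L$ and nonnegative unit vectors $\xi_x\in\ell^2\Gamma$, supported in $B(x,L)$, with $1-\langle\xi_x,\xi_y\rangle\le\varepsilon'$ for $d(x,y)\le r$. Let $\phi_z$ be the operator of multiplication by $x\mapsto\xi_x(z)$. Then $\sum_z\phi_z^2=1$, and $\sum_z\phi_za^u\phi_z$ has entries $\langle\xi_x,\xi_y\rangle\,a^u(x,y)$. It follows that
\[
\|a^u\|\le\sup_z\|1_{B(z,L)}\,a^u\,1_{B(z,L)}\|+\varepsilon'\beta^r|a|_\infty .
\]
Fix $z$ and choose a geodesic $\pi_x$ from $z$ to each $x\in B(z,L)$. Conjugate the compression of $a^u$ by the diagonal unitary with entries $u(\pi_x)$. For a path $\pi$ from $x$ to $y$ this replaces $u(\pi)$ by $u(\pi_x\pi\pi_y^{-1})$. The latter is within $1/R$ of $1$ if $u\in\cU_R$ and $R\ge2L+r$. So the compression has norm at most $\|a^1\|+\beta^r|a|_\infty/R$.
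\end{proof}

\subsection{The Banach algebra}

Fix integers $R,r\ge1$ and the measures of Proposition \ref{random}. We write $\EE$ for integration against $\PP$.

\begin{definition}
A {\bf step} is a path kernel $T$ of range $\le r$ with $|T|_\infty\le r$ and $\|T\|_R\le1$. A {\bf monomial of degree $n\ge0$} is a product of $n$ steps. Let $\cA$ be the space of functions $\cU_R\to\cN$, $u\mapsto a^u$, which can be written as
\[
a^u=\sum_j\lambda_j\,\Pi_j^u,\qquad \lambda_j\in\C,\qquad\sum_j|\lambda_j|\,2^{n_j}<\infty,
\]
where $\Pi_j$ is a monomial of degree $n_j$. The norm $\|a\|_\cA$ is the infimum of $\sum_j|\lambda_j|2^{n_j}$ over all such expressions.
\end{definition}

Thus $\cA$ is the quotient of a weighted $\ell^1$-algebra of a free monoid by a closed ideal. It is a unital Banach algebra, and $\|a^u\|\le\|a\|_\cA$ for $u\in\cU_R$. The group acts on it by the isometric automorphisms $(ga)^{gu}=g(a^u)$. A path kernel of range $\le r$ is a multiple of a step, and
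\begin{equation}\label{stepnorm}
\|a\|_\cA\le2\max\big(\|a\|_R,\ |a|_\infty/r\big).
\end{equation}

\subsection{Derivations attached to edges}

Let $e\in E$ and $u\in\cU_R$. Let $u_s$ be obtained from $u$ by multiplying its value on $e$ by $\exp(is)$. Only finitely many closed paths of length $\le R$ pass through $e$, so $u_s\in\cU_R$ for small $s$.

\begin{lemma}\label{derivation}
For $a\in\cA$ the derivative $(\delta_ea)^u=-i\frac{d}{ds}a^{u_s}\big|_{s=0}$ exists. It obeys the Leibniz rule and satisfies $\|(\delta_ea)^u\|_1\le C\|a\|_\cA$. For every vertex $x$,
\begin{equation}\label{gauge}
\sum_{e^+=x}\delta_ea-\sum_{e^-=x}\delta_ea=a\,1_x-1_x\,a .
\end{equation}
\end{lemma}

\begin{proof}
On a path kernel, $\delta_e$ multiplies $a(\pi)$ by the coefficient $[\pi](e)$. This gives \eqref{gauge} for path kernels. If $T$ is a step, $(\delta_eT)^u$ has a bounded number of nonzero entries, each of bounded norm. Hence $\|(\delta_e\Pi)^u\|_1\le Cn\le C2^n$ for a monomial of degree $n$. So the series defining $a$ may be differentiated term by term, and all assertions follow.
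\end{proof}

\subsection{Traces attached to cells}

The following proposition is the main estimate of the paper.

\begin{prop}\label{traces}
For $\sigma\in\cF_R$ and $a\in\cA$ the series
\begin{equation}
\Tr_\sigma(a)=\sum_{x\in\Gamma}\ \int\tau\big(a^u(x,x)\big)\,d\PP_\sigma(u)
\end{equation}
converges absolutely. It defines a bounded trace on $\cA$, and $\Tr_{g\sigma}(ga)=\Tr_\sigma(a)$. For every edge $e$,
\begin{equation}\label{edgecell}
\EE\Tr(\delta_ea)=\sum_{\sigma\in\cF_R}(\partial\sigma)(e)\,\Tr_\sigma(a),
\end{equation}
where the sum on the right is finite.
\end{prop}

\begin{proof}
We first show that a monomial $\Pi=T_1\cdots T_n$ satisfies
\begin{equation}\label{key}
\sum_x\Big|\int\tau\big(\Pi^u(x,x)\big)\,d\PP_\sigma(u)\Big|\le C\,2^n .
\end{equation}
Choose $\eta>0$ with $\beta^\eta\le3/2$. Let $P$ be the projection onto the ball $B(\sigma,\eta n+r)$ and let $Q=1-P$. Decomposing according to the first step which starts in this ball, we get
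\[
\Pi=\Pi_{\rm near}+\Pi_{\rm far},\qquad
\Pi_{\rm near}=\sum_{l=1}^n(QT_1)\cdots(QT_{l-1})\,P\,T_l\cdots T_n,
\]
\[
\Pi_{\rm far}=(QT_1)\cdots(QT_n).
\]

For $u\in\cU_R$ every factor is a contraction. Therefore
\[
\sum_x|\tau(\Pi^u_{\rm near}(x,x))|\le\|\Pi^u_{\rm near}\|_1\le n\Tr(P)\le n\beta^r(3/2)^n .
\]
Since $\PP_\sigma$ is carried by $\cU_R$ and has finite total variation, $\Pi_{\rm near}$ contributes at most $C2^n$ to \eqref{key}.

For the other term we expand into paths:
\[
\int\tau\big(\Pi_{\rm far}^u(x,x)\big)\,d\PP_\sigma(u)
=\sum_{\pi:\,x\to x}\tau\big(\Pi_{\rm far}(\pi)\big)\,\widehat\PP_\sigma([\pi]).
\]
Here $\sum_\pi\|\Pi_{\rm far}(\pi)\|\le(r\beta^r)^n$. Put $k=d(x,\sigma)$. Every path which occurs avoids $B(\sigma,\eta n)$, because each of its steps starts outside $B(\sigma,\eta n+r)$. It also avoids $B(\sigma,k-rn-1)$, because its length is at most $rn$. There is $b=b(\eta,r)>0$ such that $\max(\eta n,k-rn)\ge b(n+k)$ for all $n,k\ge0$. By \eqref{damping}, the contribution of $\Pi_{\rm far}$ to \eqref{key} is thus at most
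\[
C_K\,(r\beta^r)^n\sum_{k\ge0}\beta^k e^{-Kb(n+k)} .
\]
For $K$ large this is bounded independently of $n$. This proves \eqref{key}, and with it the absolute convergence and the boundedness of $\Tr_\sigma$. Equivariance is clear.

The linear combinations of monomials are dense in $\cA$, so it remains to check the two identities on path kernels. For a path kernel $a$,
\[
\Tr_\sigma(a)=\sum_{\pi\ \rm closed}\tau(a(\pi))\,\widehat\PP_\sigma([\pi]),
\]
\[
\EE\Tr(\delta_ea)=\sum_{\pi\ \rm closed}\tau(a(\pi))\,\widehat\PP([\pi])\,[\pi](e).
\]
The first series converges absolutely by \eqref{damping}, and the second is finite. The first formula defines a trace, because $\tau$ is a trace and $[\pi\pi']=[\pi'\pi]$ if $\pi\pi'$ is closed. Identity \eqref{edgecell} is the coefficient of $e$ in \eqref{stokes}. Its right hand side is a finite sum because $\cF_R$ has finitely many orbits.
\end{proof}

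\section{The determinant of de la Harpe--Skandalis}

A {\bf compact convex $\Gamma$-space} is a nonempty compact convex subset $Z$ of a locally convex space on which $\Gamma$ acts by affine homeomorphisms. We call a map $Z\to\cA$ {\bf smooth} if its composition with every affine map from a finite-dimensional simplex to $Z$ is smooth. Put
\begin{equation}
\tau_\PP(a)=\EE\,\tau\big(a^u(1,1)\big),\qquad a\in\cA .
\end{equation}

\begin{theorem}\label{det}
Let $Z$ be a compact convex $\Gamma$-space and let $p_0,p_1\in\cA$ be idempotents. Suppose that there are smooth equivariant maps $v,w:Z\to\cA$ such that
\begin{equation}\label{equiv}
v=p_1vp_0,\qquad w=p_0wp_1,\qquad wv=p_0,\qquad vw=p_1
\end{equation}
at every point of $Z$. Then $\tau_\PP(p_0)=\tau_\PP(p_1)$.
\end{theorem}

\begin{proof}
For $\zeta\in Z$ and $e\in E$ define the flow
\[
J(\zeta,e)=\EE\Tr\big(w(\zeta)\,\delta_ev(\zeta)\big).
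\]
By Lemma \ref{derivation} it is a smooth function of $\zeta$, and $J(g\zeta,ge)=J(\zeta,e)$. Its divergence at the vertex $1$ is given by \eqref{gauge}:
\[
\sum_{e^+=1}J(\zeta,e)-\sum_{e^-=1}J(\zeta,e)=\tau_\PP(wv)-\tau_\PP(vw)=\tau_\PP(p_0)-\tau_\PP(p_1).
\]
Fix $\zeta_1\in Z$, and put $\zeta_x=x\zeta_1$ and $e_s=(1,s)$. The edges which end at $1$ are the $s^{-1}e_s$, $s\in S$. Taking $\zeta=\zeta_1$ and using equivariance, we obtain
\begin{equation}\label{transport}
\tau_\PP(p_0)-\tau_\PP(p_1)=\sum_{s\in S}\big(J(\zeta_s,e_s)-J(\zeta_1,e_s)\big).
\end{equation}

We now compute the differential of $J(\cdot,e)$ on a simplex in $Z$. The idempotents $p_i$ do not depend on $\zeta$, so \eqref{equiv} gives
\begin{equation}\label{dw}
dv=p_1\,dv\,p_0,\qquad dw=-w\,dv\,w .
\end{equation}
The identities $\delta_e(wv)=\delta_ep_0$ and $p_0(\delta_ep_0)p_0=0$ give
\[
p_0\,(\delta_ew)\,p_1=-w\,(\delta_ev)\,w .
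\]
Consequently, for every $u\in\cU_R$,
\[
\Tr(dw\,\delta_ev)=-\Tr\big(dv\,w\,(\delta_ev)\,w\big)=\Tr\big((\delta_ew)\,dv\big).
\]
All these traces are defined, since each product contains a trace class factor. It follows that
\[
dJ(\cdot,e)=\EE\Tr\big(dw\,\delta_ev+w\,\delta_e(dv)\big)=\EE\Tr\big(\delta_e(w\,dv)\big).
\]
Consider the scalar one-forms $\omega_\sigma=\Tr_\sigma(w\,dv)$. By \eqref{edgecell},
\begin{equation}\label{dJ}
dJ(\cdot,e)=\sum_{\sigma\in\cF_R}(\partial\sigma)(e)\,\omega_\sigma .
\end{equation}

Write $\int_e$ for the integral along the segment from $\zeta_{e^-}$ to $\zeta_{e^+}$. The function
\[
h(e,\sigma)=(\partial\sigma)(e)\int_e\omega_\sigma
\]
on $E\times\cF_R$ is invariant under the diagonal action of $\Gamma$, and it is supported on finitely many orbits. By \eqref{transport} and \eqref{dJ}, the number $\tau_\PP(p_0)-\tau_\PP(p_1)$ is the sum of $h$ over all orbits. Since $\Gamma$ acts freely on both $E$ and $\cF_R$, we may compute this sum by fixing the cell instead of the edge:
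\begin{equation}\label{final}
\tau_\PP(p_0)-\tau_\PP(p_1)=\sum_{\sigma\in\Gamma\backslash\cF_R}\ \sum_{e\in E}(\partial\sigma)(e)\int_e\omega_\sigma .
\end{equation}

Finally, $\omega_\sigma$ is closed. Indeed, if $\partial_1,\partial_2$ are two constant vector fields on a simplex, \eqref{dw} and the trace property give
\[
d\omega_\sigma(\partial_1,\partial_2)=-\Tr_\sigma\big([\,w\,\partial_1v,\ w\,\partial_2v\,]\big)=0 .
\]
Take the simplex whose vertices are the vertices $x$ in the support of $\partial\sigma$, and map it affinely to $Z$ by $x\mapsto\zeta_x$. On this simplex $\omega_\sigma$ has a primitive. As $\partial\sigma$ is a cycle, the inner sum in \eqref{final} vanishes.
\end{proof}

\section{The Gamma element and the trace}

In this section $\Gamma$ is a countable exact group of cohomological dimension at most two over $\Q$. It need not be finitely generated. Let $A$ be a separable unital $\Gamma$-$C^*$-algebra with an invariant tracial state $\tau_A$, and let $\tau(\sum a_gg)=\tau_A(a_1)$ be the associated trace on $A\rtimes_r\Gamma$. For a compact convex $\Gamma$-space $Z$ we denote by
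\[
j:\ A\rtimes_r\Gamma\ \longrightarrow\ C(Z,A)\rtimes_r\Gamma
\]
the homomorphism induced by the inclusion of the constant functions.

\begin{prop}\label{kernel}
The homomorphism $\tau_*$ vanishes on the kernel of
\[
j_*:\ K_0(A\rtimes_r\Gamma)\to K_0(C(Z,A)\rtimes_r\Gamma).
\]
\end{prop}

\begin{proof}
After replacing $A$ by a matrix algebra over it, we may write an element of the kernel as $[P_0]-[P_1]$, where $P_0,P_1\in A\rtimes_r\Gamma$ are projections and $V^*V=P_0$, $VV^*=P_1$ for some $V\in C(Z,A)\rtimes_r\Gamma$. Let $\varepsilon>0$ be small. All constants implied by the symbol $O(\varepsilon)$ below are absolute.

{\it Approximation.} Approximate $P_0,P_1,V,V^*$ within $\varepsilon$ by finite sums $p_0',p_1',v',w'$ of the form $\sum_gf_g\,g$. For the $p_i'$ we take constant coefficients $f_g\in A$. For $v'$ and $w'$ we take coefficients which are polynomials, over $A$, in continuous affine functions on $Z$. This is possible by the Stone--Weierstrass theorem. The six elements
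\begin{equation}\label{defects}
\begin{gathered}
p_0'^2-p_0',\qquad p_1'^2-p_1',\qquad w'v'-p_0',\qquad v'w'-p_1',\\
v'-p_1'v'p_0',\qquad w'-p_0'w'p_1'
\end{gathered}
\end{equation}
have norm $O(\varepsilon)$. They involve only a finitely generated subgroup, whose reduced crossed product embeds isometrically. Both hypotheses on $\Gamma$ pass to subgroups. So in proving that
\begin{equation}\label{goal}
\tau(p_0')-\tau(p_1')=O(\varepsilon)
\end{equation}
we may assume that $\Gamma$ is finitely generated.

{\it Passage to path kernels.} Let $M$ be the von Neumann algebra generated by $A$ in the GNS representation of $\tau_A$. Choose a word for each $g\in\Gamma$, taking the empty word for $g=1$. To a finite sum $\sum f_g\,g$ and a point $\zeta\in Z$ we attach the path kernel whose value on the path which starts at $x$ and spells the word of $g$ is
\[
x\big(f_g(x^{-1}\zeta)\big),
\]
and which vanishes on all other paths. It depends equivariantly on $\zeta$. At the trivial connection it gives the image of $\sum f_g\,g$ in a regular representation.

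We keep the names $p_i',v',w'$ for the path kernels so obtained, and form the expressions \eqref{defects} in the algebra of path kernels. The ranges and supremum norms of these ten kernels are bounded uniformly in $\zeta$. Choose first $R$ large according to Lemma \ref{exact}, and then $r$ large according to \eqref{stepnorm}. In the resulting Banach algebra $\cA$, the elements $p_i',v'(\zeta),w'(\zeta)$ have norm at most $4$ and the elements \eqref{defects} have norm $O(\varepsilon)$, for all $\zeta\in Z$. The $p_i'$ are invariant and independent of $\zeta$. The maps $v',w':Z\to\cA$ are equivariant, and they are polynomial on every simplex.

{\it Correction.} For small $\varepsilon$ the binomial series defines invariant idempotents
\[
p_i=\tfrac12+\big(p_i'-\tfrac12\big)\big(1+4(p_i'^2-p_i')\big)^{-1/2}\in\cA,\qquad\|p_i-p_i'\|_\cA=O(\varepsilon).
\]
Put $v=p_1v'p_0$ and $w''=p_0w'p_1$. Then $w''v$ is within $O(\varepsilon)$ of $p_0$, and $vw''$ is within $O(\varepsilon)$ of $p_1$. So they are invertible in $p_0\cA p_0$ and $p_1\cA p_1$ respectively. The maps $v$ and $w=(w''v)^{-1}w''$ are smooth and equivariant and satisfy \eqref{equiv}. By Theorem \ref{det},
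\[
\tau_\PP(p_0)=\tau_\PP(p_1).
\]
The only closed path on which the kernel $p_i'$ can be nonzero at a given vertex is the path of length zero. Hence $\tau_\PP(p_i')=\tau(p_i')$, and \eqref{goal} follows. As $\varepsilon$ was arbitrary, $\tau(P_0)=\tau(P_1)$.
\end{proof}

We recall two facts which hold for every countable exact group $\Gamma$ and all separable coefficient algebras.
\begin{itemize}
\item There is a metrizable compact convex $\Gamma$-space $Z$ on which $\Gamma$ acts amenably, and the assembly map with coefficients in $C(Z,A)$ is an isomorphism \cite{Oz}, \cite{Hi}, \cite{Tu1}.
\item There is a $\gamma$-element $\gamma\in KK^\Gamma(\C,\C)$ \cite{Tu2}. It factors through a proper $\Gamma$-$C^*$-algebra. It acts on $K_0(A\rtimes_r\Gamma)$, naturally in $A$, as an idempotent whose range is the image of the assembly map $\mu_A$.
\end{itemize}
We can now prove our main result.

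\begin{theorem}\label{thm:gamma}
Let $\Gamma$ be a countable exact group of cohomological dimension at most two over $\Q$. Let $A$ be a separable unital $\Gamma$-$C^*$-algebra with an invariant tracial state. Then
\begin{equation}
\tau_*(\gamma\cdot x)=\tau_*(x)\qquad\text{for all }x\in K_0(A\rtimes_r\Gamma).
\end{equation}
In particular $\tau_*\big(K_0(A\rtimes_r\Gamma)\big)=\tau_*(\operatorname{im}\mu_A)$.
\end{theorem}

\begin{proof}
With $Z$ as above, $\gamma$ acts as the identity on $K_0(C(Z,A)\rtimes_r\Gamma)$. By naturality $j_*(x-\gamma\cdot x)=0$, and Proposition \ref{kernel} applies.
\end{proof}

\begin{cor}\label{cor:KK}
Let $\Gamma$ be as in Theorem \ref{thm:gamma}.
\begin{itemize}
\item[a)] The group $\tau_*(K_0(C^*_r(\Gamma)))$ is contained in the subring of $\Q$ generated by the inverses of the orders of the finite subgroups of $\Gamma$.
\item[b)] If $\Gamma$ is torsion-free, then $\tau_*(K_0(C^*_r(\Gamma)))=\Z$, and $C^*_r(\Gamma)$ has no idempotents other than $0$ and $1$.
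\end{itemize}
\end{cor}

\begin{proof}
By L\"uck's theorem \cite{Lu}, the ring in a) contains $\tau_*(\operatorname{im}\mu)$ for every discrete group. For torsion-free groups this is Atiyah's $L^2$-index theorem, and the ring is $\Z$. The last assertion follows because $\tau$ is faithful and every idempotent is equivalent to a projection.
\end{proof}

Since Theorem \ref{thm:gamma} allows noncommutative coefficients, it can be applied to one factor of a product at a time.

\begin{cor}\label{cor:products}
Let $\Gamma_1,\dots,\Gamma_k$ be as in Theorem \ref{thm:gamma}, and let $G$ be a countable group which admits a homomorphism to $\Gamma_1\times\dots\times\Gamma_k$ with amenable kernel. Then the conclusions of Corollary \ref{cor:KK} hold for $G$.
\end{cor}

\begin{proof}
Let $\varphi_i:G\to\Gamma_i$ be the components of the homomorphism and let $\gamma_i$ be the $\gamma$-element of $\Gamma_i$. By Fell's absorption principle, $g\mapsto g\otimes\varphi_i(g)$ defines a homomorphism
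\[
C^*_r(G)\to C^*_r(G)\otimes C^*_r(\Gamma_i).
\]
It preserves the canonical traces and intertwines the actions of $\varphi_i^*\gamma_i$ and $\gamma_i$ on $K$-theory. Theorem \ref{thm:gamma}, for the trivial action of $\Gamma_i$ on $A=C^*_r(G)$, therefore shows that $\varphi_i^*\gamma_i$ preserves $\tau_*$. So every $x\in K_0(C^*_r(G))$ has the same trace as
\[
y=\varphi_1^*\gamma_1\cdots\varphi_k^*\gamma_k\cdot x .
\]
The product of the $\gamma_i$ factors through a proper $\Gamma_1\times\dots\times\Gamma_k$-algebra $B$. The preimages in $G$ of the finite subgroups of this product are amenable. Hence the assembly map of $G$ with coefficients in $B$ is an isomorphism \cite{HK}, \cite{CE}. It follows that $y$ lies in the image of the assembly map of $G$, and we conclude as in Corollary \ref{cor:KK}.
\end{proof}

\end{document}
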